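\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\BB{{\bf B}}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\G{{\cal G}}
\def\U{{\cal U}}
\def\spec{\operatorname{spec}}

\title{Purely Absolutely Continuous Spectrum at High Energies for Quasi-periodic Potentials in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H=(-\Delta)^l+V$ act in $L^2(\R^d)$, where $l\geq1$ and $V$ is a quasi-periodic potential of analytic or Gevrey class. For almost every choice of frequencies and every phase, we prove that $H$ has purely absolutely continuous spectrum at high energies. If $d\geq2$, this spectrum fills a semiaxis, and each of its points carries generalized eigenfunctions close to plane waves. At small coupling, the whole spectrum is purely absolutely continuous for most frequencies. Some frequencies must be excluded: we construct small analytic quasi-periodic potentials with no absolutely continuous spectrum.
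\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the operator
\begin{equation}\label{H}
H=(-\Delta)^l+V(x)
\end{equation}
in $L^2(\R^d)$, where $l\geq1$ is an integer and
\begin{equation}\label{V}
V(x)=\sum_{n\in\Z^b}V_n e^{i\langle n,\theta\rangle}e^{i\langle n\omega,x\rangle},\qquad n\omega:=n_1\omega_1+\dots+n_b\omega_b .
\end{equation}
Here $b\geq d$, and $\theta\in\R^b$ is the phase. The vectors $\omega_1,\dots,\omega_d$ form an arbitrary fixed basis of $\R^d$, and $\omega=(\omega_{d+1},\dots,\omega_b)\in\R^{d(b-d)}$ is a parameter. We assume that
\begin{equation}\label{Vn}
V_{-n}=\overline{V_n},\qquad |V_n|\leq C_Ve^{-|n|^s}\quad\text{for some }s\in(0,1].
\end{equation}
This allows every real analytic or Gevrey function on the torus.

For $d=l=1$ the high energy region is well understood. With an analytic potential and Diophantine frequencies, absolutely continuous spectrum exists \cite{DS}, and it is pure \cite{El}. For periodic Schr\"odinger operators in dimension $d\geq2$, the spectrum is purely absolutely continuous \cite{Th} and contains a semiaxis \cite{Pa}. The latter statement is the Bethe--Sommerfeld conjecture. It can fail for almost periodic potentials \cite{DFG}.

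For quasi-periodic potentials and $d\geq2$, Karpeshina and Shterenberg \cite{KS1} proved that the absolutely continuous spectrum contains a semiaxis. They took $d=2$, $l\geq2$, and a trigonometric polynomial with frequencies in $2\pi(\Z^2+\alpha\Z^2)$, where $\alpha$ is not Liouville. They treated $l=1$, under further conditions, in \cite{KS2}. Karpeshina, Parnovski and Shterenberg \cite{KPS} obtained the same conclusion for $l=1$, all $d\geq2$, trigonometric polynomials, and almost all frequencies. These papers construct one absolutely continuous branch of the spectrum and discard the resonant momenta, so they do not exclude singular spectrum. Complete absolute continuity and exponentially decaying coefficients are both left open in \cite{KPS}. At small coupling, Shi \cite{Sh} excluded eigenvalues from a bounded energy range and suggested that the spectrum there is purely absolutely continuous. Kr\"uger \cite{Kr} found some absolutely continuous spectrum for operators on $\Z^d$.

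Our main result is the following.

\begin{theorem}\label{T1}
Fix $\omega_1,\dots,\omega_d$ and coefficients satisfying \eqref{Vn}. For almost every $\omega$ there is $E_*$ such that the following statements hold for every $\theta$.
\begin{enumerate}
\item The spectrum of $H$ in $[E_*,\infty)$ is purely absolutely continuous.
\item If $d\geq2$, the spectrum contains $[E_*,\infty)$.
\item If $d\geq2$ and $E\geq E_*$, there is a set $\B_\infty(E)$ of unit vectors, whose complement in the sphere has measure $O(E^{-c})$, with this property. For each $\nu\in\B_\infty(E)$ the equation $H\Psi=E\Psi$ has a solution
\[
\Psi(x)=e^{i\varkappa\langle\nu,x\rangle}(1+u(x)),\qquad \varkappa=E^{1/2l}+O(E^{-c}),\quad \|u\|_\infty=O(E^{-c}),
\]
where $u$ is quasi-periodic. Here $c>0$ is a constant.
\end{enumerate}
\end{theorem}

To our knowledge, statement 1 is new for $d\geq2$, $b>d$, even for trigonometric polynomials. Statements 2 and 3 extend \cite{KPS} to all potentials \eqref{Vn} and all $l$. The proof applies equally when all $b$ frequency vectors vary, as they do in \cite{KPS}. It also gives a result at all energies.

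\begin{theorem}\label{T2}
Let $\Omega\subset\R^{d(b-d)}$ be a cube and $\varepsilon>0$. For each sufficiently small real $g$ there is a set of $\omega\in\Omega$, of measure less than $\varepsilon$, outside which $(-\Delta)^l+gV$ has purely absolutely continuous spectrum for every $\theta$.
\end{theorem}

One cannot replace ``almost every'' by ``every'' in Theorem \ref{T1}. Let ${\cal X}$ be the Banach space of real functions on $(\R/2\pi\Z)^3$ with the norm $\sum_n|u_n|e^{|n|}$.

\begin{theorem}\label{T3}
For a dense $G_\delta$ set of pairs $(u,\alpha)\in{\cal X}\times\R^3$, the operator $-\Delta+\sum_{i=1}^du(x_i\alpha)$ in $L^2(\R^d)$ has no absolutely continuous spectrum.
\end{theorem}

In particular, $u$ can be arbitrarily small and the $3d$ frequency vectors can be rationally independent. A one-dimensional discrete example, due to Avila and Jitomirskaya, is reported in \cite{Ca}.

As in \cite{KPS}, the null set in Theorem \ref{T1} is not explicit and depends on the coefficients. Hence the theorem does not cover the special frequencies of \cite{KS1,KS2}. We do not treat finite smoothness, and we do not decide whether statement 2 holds for all frequencies.

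We now describe the proof. On combinations of the waves $e^{i\langle k+n\omega,x\rangle}$, the operator acts as a matrix $H(k)$ on $\Z^b$. We first show that, at \emph{every} large energy, the momenta resonant at scale $N$ have measure at most $e^{-N^\tau}$. The induction combines elimination of frequencies with Cartan's estimate. This scheme is due to Bourgain, Goldstein and Schlag \cite{BGS,B2}; see also \cite{JLS,Sh}. The first step uses two ideas of \cite{KPS}, a strong Diophantine condition and monotonicity in $|k|$. We define resonance by inequalities for the full matrix $H(k)$, which avoids boundary effects and truncation of $V$.

The isoenergetic surfaces are obtained by successive removal of directions, as in \cite{KS1}. To estimate the removed part, we use the fact that a curved surface moved along a path sweeps out volume.

For absolute continuity we keep the resonant momenta. Finite-volume eigenvalues are semi-algebraic functions of $k$. If one of them had a tiny gradient on a sizeable set, it would be almost constant on a ball, and the measure estimate forbids this. So finite-volume spectral measures have densities of controlled variation, up to small errors. They approximate the true spectral measure fast enough to force convergence in $L^1$. Related reasoning was applied to the density of states of one-frequency operators in \cite{GS}.

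Section 2 fixes the tools. Sections 3 and 4 prove the measure estimate. Statements 2 and 3 of Theorem \ref{T1} are proved in Section 5. Statement 1 and Theorem \ref{T2} are proved in Section 6, and Theorem \ref{T3} in Section 7. Three auxiliary lemmas are proved in Section 8.

\section{Preliminary Remarks}

We may assume that $V_0=0$ and that $\omega$ lies in a fixed cube $\Omega$. On $\Z^b$ we use the maximum norm. We write $B(n,L)$ for the lattice cube of radius $L$ about $n$, and $B_L=B(0,L)$. Euclidean balls are denoted by $\BB(k,r)$, and Lebesgue measure by $|\cdot|$. A \emph{dyadic} number is a power of $2$. Put
\[
\sigma=s/30,\qquad I=[\rho^{2l},(4\rho)^{2l}],
\]
where $\rho$ is a large dyadic number. All scales are assumed sufficiently large. The letters $C,c$ denote positive constants independent of $\rho$ and of the scales. When they occur as exponents, they depend only on $d,b,l,s,\Omega$, the basis, and exponents already fixed.

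For $k\in\R^d$ and bounded $\psi$ on $\Z^b$, put
\[
(H(k)\psi)(n)=|k+n\omega|^{2l}\psi(n)+\sum_mV_{n-m}\psi(m).
\]
The matrix $H(k+n\omega)$ is the translate of $H(k)$ by $n$. We write $H_\Lambda(k)$ for the restriction to $\Lambda$, and $P_L$ for the projection onto $B_L$. Unmarked norms are $\ell^2$ or operator norms. Let $t(R)=\sum_{|n|\geq R}|V_n|$, so that $t(R)\leq e^{-R^s/2}$ for large $R$.

\begin{lemma}\label{L:D}
There is $\mu_0\geq1$ such that for almost every $\omega$ there is $\gamma>0$ with
\begin{equation}\label{D}
\Big|\sum_{i=1}^ra_i\,m_i\omega\Big|\geq\gamma L^{-\mu_0}|a|
\end{equation}
for all $L\geq1$, $r\leq d$, $a\in\R^r$ and linearly independent $m_1,\dots,m_r\in B_L$.
\end{lemma}

The proof is in Appendix 1. Multiplicative constants and the threshold for $\rho$ may depend on $\gamma$ and $C_V$.

\subsection{Semi-algebraic Sets}

A set has \emph{degree} at most $D\geq2$ if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$. It has \emph{complexity} at most $D$ if, in addition, all its coordinates are bounded by $D$. The degree of a function is that of its graph. Slices of a set $S$ are written $S(\omega)$, $S(\omega,v)$. We use four standard facts, in a bounded number of variables.
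\begin{itemize}
\item[(S1)] A set defined by a first-order formula involving at most $D$ polynomials of degree at most $D$ has degree at most $D^C$ \cite[Ch.~14]{BPR}.
\item[(S2)] A set of complexity at most $D$ which contains no ball of radius $r$ has measure at most $D^Cr$. Indeed, it lies within distance $r$ of an algebraic hypersurface of degree at most $D^2$, and \cite{Wo} applies.
\item[(S3)] Any $m$ polynomials of degree at most $D$ in $p$ variables realize at most $(CmD)^p$ sign patterns \cite[Ch.~7]{BPR}.
\item[(S4)] If $S\subset\R^p\times\R$ has complexity at most $D$, its projection to $\R^p$ carries a function of degree at most $D^C$ with graph in $S$. This function is $C^1$ on an open subset of full measure and of degree at most $D^C$. A function of one variable of degree at most $D$ is $C^1$ and monotone on each of at most $D^C$ intervals, which cover its domain up to a finite set.
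\end{itemize}
For (S4), choose the midpoint of the lowest component of each fibre, and use (S1) and cell decomposition \cite[Ch.~5]{BPR}. The next two lemmas are proved in Appendices 2 and 3.

\begin{lemma}\label{L:VC}
Let $Y\subset\R^p\times\R^d$ have complexity at most $D$, and let $|Y(y)|\leq\eta$ for all $y\in\R^p$. Then the $(p+1)$-tuples of points that lie in a common slice $Y(y)$ form a set of measure at most $D^C\eta$.
\end{lemma}

\begin{lemma}\label{L:elim}
For each $p\geq0$ there is $C_1$ with the following property. Let $S\subset\Omega\times\R^d\times\R^p$ have complexity at most $D$, and let $D^{C_1}\leq L'\leq L\leq\eta^{-1/C_1}$. Then, outside a set of $\omega$ of measure at most $(L')^{-1/2}$, the inequality $|S(\omega)|\leq\eta$ implies
\[
|S(\omega,n\omega)|\leq\eta^{1/C_1}\quad\text{for all }L'\leq|n|\leq L.
\]
For $p=0$ the conclusion is that $n\omega\notin S(\omega)$.
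\end{lemma}

\subsection{Tame and Regular Sites}

\begin{definition}
A point $k$ is \emph{$(N,K)$-tame} at $z\in{\mathbb C}$ if
\begin{equation}\label{tame}
|\psi(0)|\leq K\max_{B_N}|(H(k)-z)\psi|+\tfrac14\|\psi\|_\infty\quad\text{for all }\psi\in\ell^\infty.
\end{equation}
It is \emph{$N$-tame} if this holds with $K=e^{2N^\sigma}$. It is \emph{$N$-regular} at $E\in\R$ if
\begin{equation}\label{reg}
|\psi(0)|^2\leq e^{2N^\sigma}\|P_N(H(k)-E)\psi\|^2+N^{-2b}\|\psi\|^2\quad\text{for all }\psi\in\ell^2.
\end{equation}
It is \emph{free} if $\big||k|^{2l}-E\big|\geq4t(0)+1$. Given $k$, a site $n$ has one of these properties if $k+n\omega$ has it.
\end{definition}

Free points are $(0,1)$-tame, and tameness persists when $N$ or $K$ increases. Let $Y_N(E)$ be the set of points which are not $N$-regular at $E$. We also put
\[
\A_L(k)=P_L(H(k)-E)^2P_L,\qquad w_L=e^{-L^\sigma/2}.
\]
The entries of $\A_L$ are polynomials in $(\omega,k,E)$. Let $X_L(E)$ be the set of $k$ for which $\|(H(k)-E)\psi\|<w_L$ for some unit vector $\psi$ supported in $B_L$. Equivalently, $\A_L(k)$ has an eigenvalue below $w_L^2$. Thus $X_L$ has degree at most $CL^b$, being described by the signs of the coefficients of a characteristic polynomial. If $k\in X_L(E)$, then $H_{B_L}(k)$ has an eigenvalue within $w_L$ of $E$, and some site of $B_L$ is not free.

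\begin{lemma}\label{L:stab}
\begin{enumerate}
\item The condition $k\in Y_N(E)$ is one polynomial inequality of degree at most $CN^b$ in $(\omega,k,E)$. For $|E|\leq(4\rho)^{2l}$ it implies $|k|\leq C(\rho+N^b)$.
\item If $k$ is $N$-regular at $E$, it is $N$-tame at $E$. If also $|k|\leq e^{N^{\sigma/2}}$ and $|k'-k|+|z-E|\leq5e^{-3N^\sigma}$, then $k'$ is $N$-tame at $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $\Gamma=P_N(H(k)-E)$, $K=e^{N^\sigma}$ and $\epsilon=N^{-b}$. Inequality \eqref{reg} means that $\langle(K^2\Gamma^*\Gamma+\epsilon^2)^{-1}\delta_0,\delta_0\rangle\leq1$. Since $\Gamma\Gamma^*=\A_N$, this is equivalent to
\[
K^2\langle(K^2\A_N+\epsilon^2)^{-1}\Gamma\delta_0,\Gamma\delta_0\rangle\geq1-\epsilon^2.
\]
Now apply Cramer's rule. If $\big||k|^{2l}-E\big|\geq CN^b$, the equation at the site $0$ alone gives \eqref{reg}.

2. Apply \eqref{reg} to $\psi1_{B_{2N}}$. The truncation changes $(H(k)-E)\psi$ on $B_N$ by at most $t(N)\|\psi\|_\infty$. This gives \eqref{tame} with $K=e^{2N^\sigma}$ and with $\frac18$ in place of $\frac14$. Passing to $(k',z)$ changes the diagonal entries on $B_N$ by less than $\frac18e^{-2N^\sigma}$.
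\end{proof}

\begin{lemma}\label{L:decay}
Suppose all sites of $B(n,W)$ are $(N,K)$-tame at $z$, with $N\leq W^{1/2}$ and $K\leq e^{W^\sigma}$. Then, for $\psi\in\ell^\infty$ and $f=(H(k)-z)\psi$,
\[
|\psi(n)|\leq2K\max_{B(n,2W)}|f|+e^{-W^{11\sigma}}\|\psi\|_\infty.
\]
\end{lemma}

\begin{proof}
Let $R=W^{1/2}$. For $m\in B(n,W)$, tameness applied to $\psi1_{B(m,2R)}$ gives
\[
|\psi(m)|\leq K\max_{B(n,2W)}|f|+Kt(R)\|\psi\|_\infty+\tfrac14\max_{B(m,2R)}|\psi|.
\]
Iterate $\lfloor W/2R\rfloor$ times and use $11\sigma<s/2$.
\end{proof}

For $\chi=1_{B_{L/2}}$ we have $(H(k)-z)\chi\psi=\chi f+[V,\chi]\psi$, and
\begin{equation}\label{comm}
\|[V,\chi]\psi\|_1\leq CL^b\max_{L/3\leq|n|\leq2L/3}|\psi(n)|+e^{-L^{11\sigma}}\|\psi\|_\infty.
\end{equation}
Indeed, $V_{n-m}\psi(m)$ contributes only when exactly one of $n,m$ lies in $B_{L/2}$. Then either $L/3\leq|m|\leq2L/3$ or $|n-m|\geq L/6$.

\begin{lemma}\label{L:glue}
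Let $L\leq N\leq e^{L^\sigma}$ and $k\notin X_L(E)$. Suppose the sites with $L/4\leq|n|\leq L$ are $(L^{1/3},e^{L^{\sigma/2}})$-tame at $E$. Then $k$ is $N$-regular at $E$.
\end{lemma}

\begin{proof}
Lemma \ref{L:decay} with $W=L/12$ and \eqref{comm} give
\[
w_L|\psi(0)|\leq\|(H(k)-E)\chi\psi\|\leq CL^be^{L^{\sigma/2}}\|P_Lf\|+e^{-L^{10\sigma}}\|\psi\|.
\]
Hence $|\psi(0)|\leq\frac12e^{N^\sigma}\|P_Nf\|+\frac12N^{-b}\|\psi\|$.
\end{proof}

\section{Step I}

In this section $\omega$ satisfies \eqref{D} and $E\in I$. Put $c_0=1/(40(b+\mu_0))$ and $A_0=2\mu_0+4$.

\begin{lemma}[Geometric]\label{L:geom}
Let $L_i=L_0^{A_0^i}$, where $L_0$ is large and $L_d\leq\rho^{c_0}$. For every $k$, at least one of the annuli $L_i/4\leq|n|\leq L_i$, $0\leq i\leq d$, consists of free sites.
\end{lemma}

\begin{proof}
Suppose each annulus contains a site $n_i$ which is not free. Put $k'=k+n_0\omega$, $m_i=n_i-n_0$ and $u_i=m_i\omega$. Since $|k+n_i\omega|^2=E^{1/l}+O(1)$, we have
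\[
\big|2\langle k',u_i\rangle+|u_i|^2\big|\leq C,\qquad|\langle k',u_i\rangle|\leq CL_i^2.
\]
We claim that $m_1,\dots,m_d$ are linearly independent. Otherwise let $m_i=\sum_{j<i}a_jm_j$ with $i$ minimal. By \eqref{D}, $|a|\leq CL_{i-1}^{\mu_0}|u_i|$. Therefore
\[
|u_i|^2\leq C+C|a|L_{i-1}^2\leq C+CL_{i-1}^{\mu_0+2}|u_i|.
\]
So $|u_i|\leq CL_{i-1}^{\mu_0+2}$ and $|m_i|\leq CL_{i-1}^{2\mu_0+3}$. This contradicts $|m_i|\geq L_i/8$.

By the claim and \eqref{D}, $k'=\sum a_iu_i$ with $|a|\leq CL_d^{\mu_0}|k'|$. Taking the scalar product with $k'$ gives $|k'|\leq CL_d^{\mu_0+2}<\rho/2$. But then $n_0$ is free.
\end{proof}

\begin{corollary}\label{C:base}
Let $N$ lie between two fixed positive powers of $\rho$, and take $L_d=\min(N,\rho^{c_0})$. Then
\[
Y_N(E)\subset\bigcup_{i=0}^dX_{L_i}(E),\qquad|Y_N(E)|\leq e^{-L_0^\sigma/3}.
\]
\end{corollary}

\begin{proof}
The inclusion follows from Lemmas \ref{L:geom} and \ref{L:glue}. For $L\leq\rho^{c_0}$, the set $X_L(E)$ lies in the shell $|k|=E^{1/2l}+O(L)$. Along a ray in this shell, each diagonal entry of $H_{B_L}(k)$ increases at a rate at least $1$. The same is then true of each ordered eigenvalue. Hence $|X_L(E)|\leq C\rho^{d-1}L^bw_L$.
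\end{proof}

\section{Induction}

\begin{theorem}\label{T:LDT}
There is $\tau\in(0,c_0)$ with the following property. For every large $\rho$ there is a set $\Omega_\rho$ of measure at most $C/\rho$ such that, if $\omega\notin\Omega_\rho$ satisfies \eqref{D}, then
\begin{equation}\label{LDT}
|Y_N(E)|\leq e^{-N^\tau}\quad\text{for all }E\in I
\end{equation}
and all dyadic $N\geq\rho^{\tau/20}$.
\end{theorem}

By the Borel--Cantelli lemma, for almost every $\omega$ the conclusion holds for all large dyadic $\rho$.

Put $J=d+2$ and $a=\sigma/(20b)$. A large exponent $A$ will be fixed in Lemma \ref{L:ann}, independently of $\tau$. We then take
\[
\tau=\tfrac14\sigma c_0A^{-J}A_0^{-d}.
\]
Corollary \ref{C:base} gives \eqref{LDT} for $\rho^{\tau/20}\leq N\leq\rho^{A^J}$. For larger dyadic $N$, set
\[
L_i=N^{A^{i-J}},\qquad0\leq i\leq J.
\]
Then $L_0\geq\rho$. Let $M'$ be the largest dyadic number not exceeding $L_0^{1/10}$, and $M$ the largest one not exceeding $(M')^\tau$. Both lie in $[\rho^{\tau/20},N)$. Every fixed power of $N$ is much smaller than $e^{M^\tau}$.

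\subsection{Geometric Part}

\begin{lemma}\label{L:ann}
If $A$ is large enough, the following holds outside a set of $\omega$ of measure at most $L_0^{-1}$. If \eqref{LDT} holds at the scale $M$, then for every $k$ and $E\in I$ one of the annuli $L_i^a\leq|n|\leq L_i$, $0\leq i\leq J$, consists of $M$-regular sites.
\end{lemma}

\begin{proof}
Let $S$ be the set of $(\omega,v_1,\dots,v_J)$ such that the points $k',k'+v_1,\dots,k'+v_J$ lie in $Y_M(E)$ for some $k'$ and some $E\in I$. By Lemma \ref{L:stab} and (S1), $S$ has complexity at most $L_0^C$, with $C$ independent of $A$ and $\tau$. If \eqref{LDT} holds at the scale $M$, Lemma \ref{L:VC} with the $d+1$ parameters $(k',E)$ gives $|S(\omega)|\leq L_0^Ce^{-M^\tau}$.

Suppose each annulus contains a site $n_i$ which is not $M$-regular, and put $m_i=n_i-n_0$. Then
\begin{equation}\label{chain}
(m_1\omega,\dots,m_J\omega)\in S(\omega),\qquad L_i^a/2\leq|m_i|\leq2L_i\quad(1\leq i\leq J).
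\end{equation}
We apply Lemma \ref{L:elim} to $v_1,\dots,v_J$ in turn. At step $i$ it is applied, for each choice of $m_1,\dots,m_{i-1}$, to the set obtained by substituting $v_j=m_j\omega$ for $j<i$. Substitution does not increase the complexity. There are at most $(5L_{i-1})^{bJ}$ choices, and each removes frequencies of measure at most $(L_{i-1}^{aA}/2)^{-1/2}$. For large $A$ the total is at most $L_0^{-1}$. The last step has $p=0$ and excludes \eqref{chain}.
\end{proof}

\subsection{Analytic Part}

We use Cartan's estimate in the following form \cite[Lecture 11]{Le}. Let $g$ be holomorphic for $|\zeta|\leq6$, with $|g|\leq1$ and $|g(0)|\geq e^{-u}$. If $u,h\geq1$, then $|g|\geq e^{-Cuh}$ on $[-1,1]$ outside a set of measure $Ce^{-h}$.

\begin{lemma}\label{L:Cartan}
Assume \eqref{LDT} at the scale $M'$, and let $L$ be one of the $L_i$. Let $Z$ be the set of $k\in Y_N(E)$ for which all sites with $L^a\leq|n|\leq L$ are $M$-regular. Then $|Z|\leq e^{-L^{\sigma/3}}$.
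\end{lemma}

\begin{proof}
By Lemma \ref{L:glue}, $Z\subset X_L(E)$. Put $\delta=e^{-6M^\sigma}$. At most $N^C\delta^{-d}$ balls $\BB(k_0,\delta)$ with $k_0\in Z$ cover $Z$. It suffices to show that
\begin{equation}\label{local}
|X_L(E)\cap\BB(k_0,\delta)|\leq C\delta^de^{-L^{\sigma/2}}.
\end{equation}

If $\psi$ is supported on $M$-regular sites of $B_L$, then \eqref{tame} gives $\|\psi\|_\infty\leq2e^{2M^\sigma}\|(H(k)-E)\psi\|$. So the block of $\A_L(k)$ on such sites is at least $e^{-5M^\sigma}$. The same holds with $M'$ in place of $M$.

The matrix $\A_L$ and its gradient have norms at most $N^C$ near $k_0$. Hence its block on the annulus has an inverse of norm at most $2e^{5M^\sigma}$ for all complex $k$ with $|k-k_0|\leq13\delta$. Let ${\cal S}(k)$ be the Schur complement of this block. It is a holomorphic matrix of size $m\leq L^{\sigma/10}$, and
\begin{equation}\label{schur}
\|{\cal S}\|\leq\delta^{-1},\qquad\|{\cal S}^{-1}\|\leq\|\A_L^{-1}\|\leq\delta^{-2}(1+\|{\cal S}^{-1}\|).
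\end{equation}

The set of $k$ for which some site of $B_L$ is not $M'$-regular has measure at most $CL^be^{-M}$. This is less than $|\BB(k_0,\delta)|$. So there is $k_1\in\BB(k_0,\delta)$ with $\|\A_L(k_1)^{-1}\|\leq e^{5(M')^\sigma}$. The function $g=\det(\delta{\cal S})$ satisfies $|g|\leq1$ and $|g(k_1)|\geq e^{-11L^{\sigma/5}}$.

Apply Cartan's estimate with $h=L^{\sigma/2}$ on each line $k_1+2\delta\zeta e$, where $e$ is a real unit vector. Integrating in polar coordinates, we get $|g|\geq e^{-CL^{7\sigma/10}}$ on $\BB(k_0,\delta)$, outside a set of measure $C\delta^de^{-h}$. At these points $\|(\delta{\cal S})^{-1}\|\leq1/|g|$, and \eqref{schur} gives $\|\A_L^{-1}\|\leq w_L^{-2}$. This proves \eqref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:LDT}]
Let $\Omega_\rho$ be the union of the exceptional sets of Lemma \ref{L:ann} over dyadic $N>\rho^{A^J}$. Its measure is at most $\sum_NN^{-A^{-J}}\leq C/\rho$. For the remaining $\omega$, induction on $N$ and the last two lemmas give
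\[
|Y_N(E)|\leq(J+1)e^{-L_0^{\sigma/3}}\leq e^{-N^\tau}.\qedhere
\]
\end{proof}

\section{Isoenergetic Sets. Generalized Eigenfunctions of $H$}

In this section $d\geq2$, $E\in I$, and $\omega$ satisfies \eqref{D} and \eqref{LDT}. Let $T$ be a large integer, chosen after $\tau$. Let $N_0$ be the largest dyadic number with $N_0^T\leq\rho^{c_0}$, and put
\[
N_j=N_0^{T^j},\qquad\eta_j=e^{-N_j^{2\sigma}},\qquad\kappa=\rho^{-2l+11/10}.
\]
Define $\Lambda_1=B_{N_1}\setminus\{0\}$, and $\Lambda_i=B_{N_i}\setminus B_{N_{i-1}}$ for $i\geq2$.

\subsection{Perturbation Formulas}

Call $k$ \emph{$j$-good} if it has the following three properties:
\begin{itemize}
\item $\rho/2\leq|k|\leq8\rho$;
\item $\big||k+n\omega|^{2l}-E\big|\geq2/\kappa$ for $n\in\Lambda_1$;
\item for $2\leq i\leq j$, the sites of $\Lambda_i$ are $N_{i-2}$-tame at every $z$ with $|z-E|\leq\eta_i$.
\end{itemize}
For $j\geq1$ and any $k$, put $z_j=E+i\eta_j$ and
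\[
G_j=(H_{B_{N_j}\setminus\{0\}}(k)-z_j)^{-1},\quad\psi_j=\delta_0-G_j(V_n)_{n\neq0},\quad F_j=\operatorname{Re}\big((H(k)-E)\psi_j\big)(0).
\]
Vectors are restricted to $B_{N_j}\setminus\{0\}$ before $G_j$ is applied, and are extended by zero afterwards. The function $F_j$ is rational in $(\omega,k,E)$, of degree at most $CN_j^b$, and has no real poles. Write $\|f\|_{(\beta)}=\sup_ne^{|n|^\beta}|f(n)|$.

\begin{lemma}\label{L:G}
If $k$ is $j$-good and $5\sigma\leq\beta\leq10\sigma$, then $\|G_jf\|_{(\beta-\sigma)}\leq C\kappa\|f\|_{(\beta)}$.
\end{lemma}

\begin{corollary}\label{C:F}
At a $j$-good point, $\|\psi_j-\delta_0\|_{(9\sigma)}\leq C\kappa$ and
\begin{equation}\label{C2}
\big\|\nabla^p\big(F_j-|k|^{2l}+E\big)\big\|\leq\rho^{-1/2},\qquad p=0,1,2.
\end{equation}
At a $(j+1)$-good point, $\|\psi_{j+1}-\psi_j\|_{(7\sigma)}\leq C\kappa\eta_j$ and $|F_{j+1}-F_j|\leq\eta_j$.
\end{corollary}

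\begin{proof}[Proof of Lemma \ref{L:G}]
Let $\|f\|_{(\beta)}=1$ and $\phi=G_jf$. Then $\|\phi\|_\infty\leq C/\eta_j$. Apply Lemma \ref{L:decay} at a site $n$ with $W=|n|/3$. If $2|n|\leq N_1$, the sites involved are $(0,\kappa)$-tame. Otherwise they are $(W^{1/2},e^{W^\sigma})$-tame, and $\kappa\geq e^{-|n|^\sigma}$. In both cases
\begin{equation}\label{phi}
|\phi(n)|\leq C\kappa e^{-|n|^{\beta-\sigma/2}}+Ce^{-|n|^{10\sigma}}\|\phi\|_\infty,\qquad0<|n|\leq N_j/2.
\end{equation}
For bounded $n$ this is trivial. Let $\chi=1_{B_{N_j/4}}$. We have $(1-\chi)\phi=G_j\big((1-\chi)f-[V,\chi]\phi\big)$. By \eqref{comm}, \eqref{phi} and $\|G_j\|\leq1/\eta_j$,
\begin{equation}\label{outer}
\|(1-\chi)\phi\|\leq\kappa e^{-N_j^{\beta-\sigma}}.
\end{equation}
For $0<|n|\leq N_j/4$, tameness and the decay of $f$ give $|\phi(n)|\leq\kappa+\frac14\|\phi\|_\infty$. Together with \eqref{outer} this gives $\|\phi\|_\infty\leq2\kappa$. The lemma now follows from \eqref{phi} and \eqref{outer}.
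\end{proof}

\begin{proof}[Proof of Corollary \ref{C:F}]
The first bound is immediate. A derivative of $H(k)$ of order $p$ is diagonal, with entries at most $C\rho^{2l-p}(1+|n|)^{2l}$. For a directional derivative,
\[
\partial\psi_j=-G_j(\partial H)\psi_j,\qquad\partial^2\psi_j=-G_j\big((\partial^2H)\psi_j+2(\partial H)\partial\psi_j\big).
\]
So $\|\partial\psi_j\|_{(7\sigma)}\leq C\kappa^2\rho^{2l-1}$ and $\|\partial^2\psi_j\|_{(5\sigma)}\leq C\kappa^3\rho^{4l-2}$. Both are $O(\rho^{-7/10})$. Since $F_j=|k|^{2l}-E+\operatorname{Re}\sum_{n\neq0}V_{-n}\psi_j(n)$, we get \eqref{C2}.

Next, $\psi_{j+1}-\psi_j=-G_{j+1}h$, where $h=(H(k)-z_{j+1})\psi_j$ off the origin. On $B_{N_j}\setminus\{0\}$ we have $h=(z_j-z_{j+1})\psi_j$. Outside $B_{N_j}$ we have $|h(n)|\leq Ce^{-(|n|/2)^{9\sigma}}$. So $\|h\|_{(8\sigma)}\leq C\eta_j$, and the lemma applies.
\end{proof}

Wherever \eqref{C2} holds with $\rho/2\leq|k|\leq8\rho$, the gradient of $F_j$ is almost radial and has size comparable to $\rho^{2l-1}$. Its Hessian lies between $c\rho^{2l-2}$ and $C\rho^{2l-2}$.

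\subsection{Construction of the Isoenergetic Sets}

Let $\B_1$ be the set of unit vectors $\nu$ with $|\langle\nu,n\omega\rangle|\geq\rho^{-1/20}$ for all $n\in\Lambda_1$. By \eqref{D}, its complement has measure at most $C\rho^{-1/20}N_1^{b+\mu_0}\leq C\rho^{-1/40}$. Put
\[
\U=\big\{k:\ \big||k|-E^{1/2l}\big|\leq\rho^{-1/3},\ |\langle k,n\omega\rangle|\geq\tfrac12\rho^{19/20}\text{ for }n\in\Lambda_1\big\}.
\]
On $\U$ we have $|k+n\omega|^2-E^{1/l}=2\langle k,n\omega\rangle+O(\rho^{2/3})$ for $n\in\Lambda_1$. So all points of $\U$ are $1$-good. For $\nu\in\B_1$, let $k_1(\nu)$ be the zero of $F_1$ in $\U$ on the ray through $\nu$. Then $|k_1|=E^{1/2l}+O(\rho^{-1})$. We set $k_0=k_1$, $r_1=\rho^{-1}$, and $r_j=e^{-3N_{j-2}^\sigma}$ for $j\geq2$.

Suppose $k_1,\dots,k_j$ are defined on $\B_j$, with $F_i(k_i)=0$ and $|k_{i+1}-k_i|\leq\eta_i$. Define
\[
\B_{j+1}=\{\nu\in\B_j:\ k_{j-1}(\nu)+n\omega\notin Y_{N_{j-1}}(E)\text{ for all }n\in\Lambda_{j+1}\}.
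\]
Let $\nu\in\B_{j+1}$. For $2\leq i\leq j+1$, the ball $\BB(k_j,2r_{j+1})$ lies within distance $4r_i$ of $k_{i-2}$. By Lemma \ref{L:stab}, all its points are $(j+1)$-good. Also $|F_{j+1}(k_j)|\leq\eta_j$, which is much smaller than $r_{j+1}$. So $F_{j+1}$ has a zero $k_{j+1}$ on the same ray, with $|k_{j+1}-k_j|\leq\eta_j$. This continues the construction. For every $j$, the ball $\BB(k_j,r_j)$ consists of $j$-good points.

\subsection{Resonant Directions}

An \emph{$r$-patch} of $F_j$ with centre $k$ is a set $\{F_j=0\}\cap\BB(k,r)$, where $F_j(k)=0$, $\rho/2\leq|k|\leq8\rho$, and \eqref{C2} holds on $\BB(k,r)$.

\begin{lemma}\label{L:patch}
Let $Z\subset\R^d$ have degree at most $D$, where $D\geq\max(N_j,\rho)$. Suppose that $k_j(\nu)\in Z$ for a set of $\nu\in\B_j$ of measure at least $1/D$. Then $Z$ contains an $r$-patch of $F_j$ for every $r\leq\min(r_j/4,D^{-C})$.
\end{lemma}

\begin{proof}
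The centres of $r_j$-patches that belong to $Z$ form a set $Z'$ of complexity at most $D^C$. It contains the given points $k_j(\nu)$. Use (S4) and (S2) in a chart of the sphere. They give a cap of radius $D^{-C}$ and a $C^1$ function $\varkappa$ on it with $\varkappa(\nu)\nu\in Z'$. Since $F_j$ vanishes on this graph, \eqref{C2} gives $|\nabla\varkappa|\leq1$.

Let $k$ be the point of the graph over the centre of the cap. Over the directions of $\BB(k,r)$ the graph stays in $\BB(k,r_j)$. In that ball each ray meets $\{F_j=0\}$ at most once. So the graph contains the $r$-patch with centre $k$.
\end{proof}

\begin{lemma}\label{L:B2}
$|\B_1\setminus\B_2|\leq C/\rho$.
\end{lemma}

\begin{proof}
By Corollary \ref{C:base}, $Y_{N_0}(E)$ is covered by $d+1$ sets $X_L(E)$ with $N_0^c\leq L\leq N_0$. Fix such an $L$ and $n\in\Lambda_2$. Write $F=F_1$, $w=w_L$ and $v=n\omega$. By Lemma \ref{L:patch} and summation over $n$, it suffices to exclude the following situation: an $r$-patch $\Sigma$, where $r=\rho^{-C}\leq\rho^{-1}$, has centre $k$ with $k/|k|\in\B_1$ and satisfies $\Sigma+v\subset X_L(E)$. Note that $w$ is smaller than every power of $1/\rho$.

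Some site $m\in B_L$ is not free for $k+v$. Put $v'=(n+m)\omega$ and $y=k+v'$. Then $|y|$ and $|k|$ both equal $E^{1/2l}+O(\rho^{-1})$. By \eqref{D}, $|v'|\geq\rho^{-C}$. Let $k(t)$, $|t|\leq r/2$, be a unit speed geodesic in $\Sigma$ with $k(0)=k$. It satisfies
\[
\ddot k=-\langle\nabla^2F\,\dot k,\dot k\rangle\,\nabla F/|\nabla F|^2=O(\rho^{-1}).
\]

\emph{Case 1: $|y-k|\geq\rho^{1/4}$ and $|y+k|\geq\rho^{1/4}$.} The distance from $y$ to the line $\R k$ is at least $\frac12\rho^{1/4}$. So we can choose $\dot k(0)$ with $\langle\dot k(0),y\rangle\geq\frac13\rho^{1/4}$. Since $L\leq\rho^{1/40}$, each diagonal entry of $H_{B_L}(k(t)+v)$ increases at a rate at least $1$. Hence so does each ordered eigenvalue. For every $t$ some eigenvalue is within $w$ of $E$. Thus $r\leq CL^bw$, which is false.

In the remaining cases $y(t)=k(t)+v'$ lies in $\U$. We show that $h(t)=F(y(t))$ satisfies
\begin{equation}\label{h}
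|h(t)|\leq Cw.
\end{equation}
Translating by $m$ the vector in the definition of $X_L$, we obtain a unit vector $\psi$, supported in $B_{2L}$, with $\|(H(y(t))-E)\psi\|<w$. On $\U$ we have $\|G_1\|\leq1$. Hence $\|\psi-\psi(0)\psi_1\|\leq w+\eta_1\leq2w$, and $|\psi(0)|\geq\frac12$. The equation at the site $0$ now gives \eqref{h}.

\emph{Case 2: $|y+k|<\rho^{1/4}$.} Here $\langle\nabla F(y(t)),\nabla F(k(t))\rangle<0$. Therefore
\[
h''=\langle\nabla^2F(y(t))\dot k,\dot k\rangle+\langle\nabla F(y(t)),\ddot k\rangle\geq c.
\]
So $\max|h|\geq cr^2$, contrary to \eqref{h}.

\emph{Case 3: $|v'|<\rho^{1/4}$.} The segment from $k(t)$ to $y(t)$ lies in $\U$. Taylor's formula and \eqref{h} give $|\langle\nabla F(k),v'\rangle|\leq C\rho^{2l-2}|v'|^2+Cw$. So we can choose the geodesic with $\dot k=v'/|v'|+O(\rho^{-1/2})$. By convexity,
\[
h'=\langle\nabla F(y(t))-\nabla F(k(t)),\dot k\rangle\geq c|v'|.
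\]
So $\max|h|\geq cr|v'|$, again contrary to \eqref{h}.
\end{proof}

\begin{lemma}\label{L:Bj}
Let $j\geq1$. Outside a set of $\omega$ of measure at most $N_{j+1}^{-1/2}$, we have $|\B_{j+1}\setminus\B_{j+2}|\leq C/N_{j+2}$ for all $E\in I$.
\end{lemma}

\begin{proof}
Put $N=N_j$ and $r=e^{-N^{\tau/2}}$. For large $T$ we have $r\leq r_j/4$. Let $S$ be the set of $(\omega,v)$ such that $\Sigma+v\subset Y_N(E)$ for some $E\in I$ and some $r$-patch $\Sigma$ of $F_j$ at this energy. Since $\rho\leq N^{2/c_0}$, the complexity of $S$ is at most $N^C$, with $C$ independent of $T$. We claim that \eqref{LDT} implies
\begin{equation}\label{Sw}
|S(\omega)|\leq e^{-N^\tau/3d}.
\end{equation}
Granting this, Lemma \ref{L:elim} gives $n\omega\notin S(\omega)$ for all $n\in\Lambda_{j+2}$, outside the stated set of $\omega$. Apply Lemma \ref{L:patch} with $Z=Y_N(E)-n\omega$ and $D=N_{j+2}^{b+1}$. It shows that each $n$ removes directions of measure less than $1/D$. Summation over $n$ proves the lemma.

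To prove \eqref{Sw}, divide the range of the centres into $(C\rho/r)^d$ cubes of diameter $r/4$. Fix one cube. Let $S'$ be the set of $v$ for which the centre can be taken in it, and suppose $|S'|>0$. By (S4), select an admissible energy $E(v)$ on $S'$. Split the set where this function is $C^1$ according to the three possibilities
\[
\partial_1E=\partial_2E=0,\qquad|\partial_2E|\leq|\partial_1E|\neq0,\qquad|\partial_1E|<|\partial_2E|.
\]
By (S2), one of the parts contains a ball $\BB(v_0,2t)$ with $t=\min(N^{-C}|S'|,r^2)$. In each case $E(v)$ has a constant value $E_0$ along a path in the closed ball of radius $t$, from $v_0$ to a point $v_1$ with $|v_1-v_0|=t$. In the last two cases the path is a graph of slope at most $1$, given by the implicit function theorem.

Let $F$ be $F_j$ at the energy $E_0$, and let $k_*$ be the centre of the patch belonging to $v_0$. For every $v$ on the path,
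\begin{equation}\label{sweep}
\big(\{F=0\}\cap\BB(k_*,r/2)\big)+v\subset Y_N(E_0).
\end{equation}
Put $u=(v_1-v_0)/t$. There is a zero $k\in\BB(k_*,r/4)$ of $F$ with
\[
|\langle\nabla F(k),u\rangle|\geq cr\rho^{2l-2}.
\]
Indeed, if $k_*$ fails this test, then $F$ has a zero within $O(r^2/\rho)$ of $k_*+ru/5$. By convexity, that zero passes the test when $c$ is small.

Let $x$ be within distance $c'tr/\rho$ of $k+(v_0+v_1)/2$, where $c'$ is small. By Taylor's formula, $F(x-v_0)$ and $F(x-v_1)$ have opposite signs. So $F(x-v)=0$ for some $v$ on the path, and $x\in Y_N(E_0)$ by \eqref{sweep}. Thus $Y_N(E_0)$ contains a ball of radius $c'tr/\rho$. Now \eqref{LDT} gives $t\leq e^{-N^\tau/2d}<r^2$. Hence $|S'|\leq N^Ce^{-N^\tau/2d}$, and summation over the cubes gives \eqref{Sw}.
\end{proof}

\subsection{Generalized Eigenfunctions}

\begin{proof}[Proof of Theorem \ref{T1}, statements 2 and 3]
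The exceptional measures in Lemma \ref{L:Bj} are summable over $j$ and dyadic $\rho$. So, for almost every $\omega$ and all large $\rho$, the set $\B_\infty(E)=\bigcap_j\B_j$ has complement of measure $O(\rho^{-1/40})$ for every $E\in I$.

Let $\nu\in\B_\infty(E)$. The limit $k=\lim k_j(\nu)$ lies in every ball $\BB(k_j,r_j)$. So it is $j$-good for all $j$, and $F_j(k)\to0$. By Corollary \ref{C:F}, $\psi_j(k)$ converges to a vector $\psi$ with $\psi(0)=1$ and $\|\psi-\delta_0\|_{(7\sigma)}\leq C\kappa$. The vector $(H(k)-E)\psi$ vanishes off the origin, and its value at the origin has zero real part. That value equals $\langle(H(k)-E)\psi,\psi\rangle$, which is real. Hence $H(k)\psi=E\psi$. The function
\[
\Psi(x)=\sum_n\psi(n)e^{i\langle n,\theta\rangle}e^{i\langle k+n\omega,x\rangle}
\]
has the properties in statement 3. All its derivatives are bounded, and $|\Psi|\geq\frac12$. Its smooth cutoffs to large balls form a Weyl sequence, so $E\in\spec H$.
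\end{proof}

\section{Proof of Absolute Continuity of the Spectrum}

Here $d\geq1$ and $\rho$ is fixed. We assume that $\omega$ satisfies the conclusion of Theorem \ref{T:LDT}. Let $R\to\infty$ through dyadic values. Let $M$ be the largest dyadic number not exceeding $R^{c_1}$, where $c_1\leq1/10$ is a small constant. A quantity is \emph{negligible} if it is $O(e^{-R^c})$ for some $c>0$.

\subsection{Sets $\G_R$}

Fix a cube $Q\subset\R^d$. Let $\G_R$ be the set of $k\in Q$ such that, for every $E\in I$, any two sites of $B_R$ which are not $M$-regular are at distance less than $R/8$. This set has degree at most $R^C$.

\begin{lemma}\label{L:double}
For almost every $\omega$ under consideration and every $Q$, the measure $|Q\setminus\G_R|$ is negligible.
\end{lemma}

\begin{proof}
Let $S$ be the set of $(\omega,v,k)$ such that $k$ and $k+v$ lie in $Y_M(E)$ for some $E\in I$. Its complexity is at most $M^C$. Lemma \ref{L:VC} with the single parameter $E$ gives $|S(\omega)|\leq M^Ce^{-M^\tau}$. For small $c_1$, Lemma \ref{L:elim} applies to $R/8\leq|m|\leq2R$. It shows that $|S(\omega,m\omega)|$ is negligible, outside a set of $\omega$ of measure $(R/8)^{-1/2}$. These measures are summable over $R$. Finally, $Q\setminus\G_R$ is covered by at most $CR^{2b}$ translates of the sets $S(\omega,m\omega)$.
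\end{proof}

Put $G_k(z)=(H_{B_R}(k)-z)^{-1}$, $g_k=G_k(z)\delta_0$ and $\chi=1_{B_{R/2}}$.

\begin{lemma}\label{L:err}
Let $z=E\pm i\eta$, where $E\in I$ and $e^{-R^{3\sigma}}\leq\eta\leq e^{-R^{2\sigma}}$. Then $e_k=(H(k)-z)\chi g_k-\delta_0$ satisfies
\[
\sum_n\sup_{k\in\G_R}|e_k(n)|\leq e^{-R^{9\sigma}}.
\]
\end{lemma}

\begin{proof}
For $k\in\G_R$, either all sites with $R/4\leq|n|\leq R$ are $M$-regular at $E$, or all sites of $B_{R/8}$ are. Regular sites are tame at $z$ and $\bar z$ by Lemma \ref{L:stab}. Let $R/3\leq|n|\leq2R/3$ and $W=R/12$. In the first case apply Lemma \ref{L:decay} to $g_k$ at the site $n$. In the second case apply it to $G_k(\bar z)\delta_n$ at the site $0$. In both cases $|g_k(n)|\leq\eta^{-1}e^{-W^{11\sigma}}$.

Since $e_k=[V,\chi]g_k$, inequality \eqref{comm} gives $\|e_k\|_1\leq e^{-R^{10\sigma}}$. We use this bound for $|n|\leq R$. For $|n|>R$ we use $|e_k(n)|\leq\eta^{-1}t(|n|/2)$.
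\end{proof}

\subsection{Finite-volume Spectral Measures}

Let $\lambda_1(k)\leq\lambda_2(k)\leq\dots$ be the eigenvalues of $H_{B_R}(k)$. Let $\Pi_j(k)$ be the corresponding eigenprojection, replaced by $0$ when $\lambda_j=\lambda_{j-1}$. For $n\in B_{R/2}$ put
\[
a_{nj}(k)=1_{\G_R}(k)\,1_Q(k+n\omega)\,(\Pi_j(k)\delta_0)(n).
\]
Then $|a_{nj}|\leq1$. The functions $\lambda_j$, $\operatorname{Re}a_{nj}$ and $\operatorname{Im}a_{nj}$ have degree at most $R^C$. Indeed, Descartes' rule of signs counts the eigenvalues below a given number, Cramer's rule gives $G_k(z)$, and the eigenprojection is $\lim_{z\to\lambda_j}(\lambda_j-z)G_k(z)$. So (S1) applies. Define the complex measure
\[
m_R=\sum_{n,j}e^{i\langle n,\theta\rangle}(\lambda_j)_*(a_{nj}\,dk),
\]
where the star denotes the image measure. Its norm is at most $R^C$. Put $\zeta=e^{-R^\sigma}$.

\begin{lemma}\label{L:BV}
Up to a measure of negligible norm, the restriction of $m_R$ to $I$ has a density $p_R$ with $\|p_R\|_{L^1}\leq R^C$ and total variation at most $R^C/\zeta$.
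\end{lemma}

\begin{proof}
It suffices to treat one pair $(n,j)$, since there are at most $R^C$ pairs. We consider only those $k\in Q$ at which $\lambda_j$ lies in $I$ and is differentiable. The points with $|a_{nj}|<\zeta$ contribute negligible mass.

Next consider the set where $|a_{nj}|\geq\zeta$ and $|\nabla\lambda_j|\leq\zeta$. Suppose it contains a ball, and let $E\in I$ be the value of $\lambda_j$ at the centre. On the ball, $|\lambda_j(k)-E|\leq C\zeta$. Also, the normalized eigenvector $\psi=\Pi_j\delta_0/\|\Pi_j\delta_0\|$ satisfies $|\psi(0)|\geq\zeta$. If all sites of $B_{R/8}$ were $M$-regular at $E$, they would be tame at $\lambda_j(k)$. Lemma \ref{L:decay} would then give $|\psi(0)|<\zeta$. So the ball is covered by the sets $Y_M(E)-m\omega$ with $m\in B_{R/8}$. By \eqref{LDT} its radius is negligible. By (S2), the whole set has negligible measure.

On the remaining set, $|\partial_i\lambda_j|\geq\zeta/d$ for some $i$. Partition it according to the first such $i$, and integrate first along lines parallel to the $i$-th axis. By (S4), each line splits into at most $R^C$ relevant intervals. On each of them $\lambda_j$ is $C^1$ and strictly monotone, and the real and imaginary parts of $a_{nj}/|\partial_i\lambda_j|$ are monotone and bounded by $d/\zeta$. The image measure of such an interval has a density of total variation at most $C/\zeta$. Sum over the intervals and integrate over the lines.
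\end{proof}

\subsection{Proof of Absolute Continuity}

\begin{proof}[Proof of Theorem \ref{T1}, statement 1]
Let $f$ and $f_R$ have Fourier transforms $1_Q$ and $1_{\G_R}$. Put $\mu_f=\langle1_{(\cdot)}(H)f,f\rangle$ and $\mu_R=\langle1_{(\cdot)}(H)f_R,f\rangle$. By Lemma \ref{L:double}, the norm $\|\mu_f-\mu_R\|\leq\|f-f_R\|\|f\|$ is negligible.

For $z$ as in Lemma \ref{L:err}, define
\[
u(x)=(2\pi)^{-d/2}\sum_{n\in B_{R/2}}e^{i\langle n,\theta\rangle}\int_{\G_R}g_k(n)e^{i\langle k+n\omega,x\rangle}\,dk.
\]
The function $(H-z)u-f_R$ is given by the same formula, with $e_k$ in place of $g_k$ and with the sum over all $n$. By Plancherel's theorem its norm is at most $Ce^{-R^{9\sigma}}$. Therefore
\begin{equation}\label{stieltjes}
\int\frac{d\mu_R(\lambda)}{\lambda-z}=\langle u,f\rangle+O(e^{-R^{8\sigma}})=\int\frac{dm_R(\lambda)}{\lambda-z}+O(e^{-R^{8\sigma}}).
\end{equation}

Let ${\cal P}_\eta$ be the Poisson kernel, and let $I_0$ be a compact interval in the interior of $I$. Subtract the two versions of \eqref{stieltjes} for $z=E\pm i\eta$. This shows that ${\cal P}_\eta*\mu_R-{\cal P}_\eta*m_R$ is negligible on $I_0$. The part of $m_R$ outside $I$ contributes $O(R^C\eta)$ there. By Lemma \ref{L:BV},
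\[
\|{\cal P}_\eta*p_R-p_R\|_{L^1}\leq R^C\int{\cal P}_\eta(h)\min(|h|/\zeta,2)\,dh\leq R^C(\eta/\zeta)^{1/2},
\]
which is negligible. Altogether,
\[
\|{\cal P}_\eta*\mu_f-p_R\|_{L^1(I_0)}=O(e^{-R^c}),\qquad e^{-R^{3\sigma}}\leq\eta\leq e^{-R^{2\sigma}}.
\]
Put $\eta(R)=e^{-R^{2\sigma}}$. Both $\eta(R)$ and $\eta(2R)$ lie in this range. Hence ${\cal P}_{\eta(R)}*\mu_f$ is a Cauchy sequence in $L^1(I_0)$. It converges weakly to $\mu_f$, so $\mu_f$ is absolutely continuous in the interior of $I_0$.

The functions $f$ span a dense subspace of $L^2(\R^d)$, and no condition on $\theta$ was used. The interiors of the intervals $I$, for all large dyadic $\rho$, cover a semiaxis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
All estimates above are uniform for $|g|\leq1$. Choose $\gamma$, and then a dyadic $\rho_0$, so that \eqref{D} and Theorem \ref{T:LDT} for all $\rho\geq\rho_0$ remove frequencies of measure less than $\varepsilon/2$.

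It remains to treat $I=[-1,(4\rho_0)^{2l}]$. Apart from Step I, Sections 4 and 6 use only the bound $|E|\leq(4\rho)^{2l}$. So it suffices to check \eqref{LDT} for $\rho_0^{\tau/20}\leq N\leq\rho_0^{A^J}$. For these finitely many $N$ and small $g$, the equation at the site $0$ shows that $k$ is $N$-regular whenever $\big||k|^{2l}-E\big|\geq e^{-N^\sigma/2}$. The other $k$ have measure at most $C\rho_0^de^{-N^\sigma/4l}\leq e^{-N^\tau}$. The induction then removes frequencies of measure at most $C/\rho_0$, which is less than $\varepsilon/2$ for large $\rho_0$.
\end{proof}

\section{Exceptional Frequencies}

The proof of Theorem \ref{T3} combines a category argument in the manner of \cite{Si} with separation of variables as in \cite{DFG}. The idea of moving the gaps of periodic operators across all energies comes from \cite{Av}.

Let $h=-d^2/dt^2+u(t\alpha)$. Choose unit vectors $f_1,f_2,\dots\in C_0^\infty(\R)$ which are dense in the unit sphere of $L^2(\R)$. Let $\mu_i$ be their spectral measures for $h$. Let ${\cal O}_m$ be the set of $(u,\alpha)$ for which some open set $U\subset\R$ satisfies
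\[
\mu_i(U)>1-1/m\quad(i\leq m),\qquad|U+\dots+U|<1/m\quad(d\text{ summands}).
\]
The set ${\cal O}_m$ is open, since the $\mu_i$ depend weakly continuously on $(u,\alpha)$. The spectral measure of a product vector for the $d$-dimensional operator is a convolution of $d$ measures $\mu_i$. On $\bigcap_m{\cal O}_m$ all these convolutions are singular. So Theorem \ref{T3} follows once we show that each ${\cal O}_m$ is dense.

Fix $(u,\alpha)$ and $m$. All potentials below are bounded by $B=\|u\|_\infty+1$. Choose $\Lambda$ so that $\mu_i((\Lambda,\infty))<1/2m$ for $i\leq m$ and all such potentials. This is possible because $\|hf_i\|$ is bounded.

\begin{lemma}\label{L:gaps}
After an arbitrarily small change of $(u,\alpha)$, there is $\xi\in\Z^3$ with the following property. For every $E\leq\Lambda$ there is $y$ such that $E$ is outside the spectrum of
\[
h_y=-d^2/dt^2+u(t\alpha+y\xi).
\]
\end{lemma}

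\begin{proof}
Make $\alpha$ rational, and choose $n,\xi\in\Z^3$ with $\langle n,\alpha\rangle=0$ and $\langle n,\xi\rangle=1$. Keeping $n,\xi$ fixed, we can move $\alpha$ slightly among the rational vectors of $n^\perp$ so that the minimal period $q$ of the orbit $t\alpha$ is as large as we wish. Only bands of $h_y$ with index at most $Cq$ meet $(-\infty,\Lambda+1]$. Each has length at most $C/q$, since the band functions have bounded slope and the quasimomentum ranges over $[0,\pi/q]$.

Add $p_1\cos\langle n,\cdot\rangle+p_2\sin\langle n,\cdot\rangle$ to $u$. This shifts $h_0,h_{\pi/2},h_\pi$ by $p_1,p_2,-p_1$. If the $j$-th bands of the three shifted operators have a common point, then $(p_1,p_2)$ lies in a square of side $C/q$ determined by $j$. These squares have total area at most $C/q$. The permitted size of $(p_1,p_2)$ does not depend on $q$. So for large $q$ we can arrange that no $E\leq\Lambda$ lies in a band of the same index for all three values of $y$. This property survives small changes of $u$.

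Next we open the gaps. Let ${\cal M}(E,y)\in SL_2(\R)$ be the monodromy matrix, and $\phi_1,\phi_2$ the fundamental solutions. When $w$ is added to $u$, the first variation of ${\cal M}$ is
\[
{\cal M}\int_0^qw(t\alpha+y\xi)\begin{pmatrix}-\phi_1\phi_2&-\phi_2^2\\ \phi_1^2&\phi_1\phi_2\end{pmatrix}dt.
\]
The functions $\phi_1^2,\phi_1\phi_2,\phi_2^2$ are linearly independent. Restrictions of trigonometric polynomials $w$ to the orbit are dense in $L^2(0,q)$. So the variation maps onto the tangent space of $SL_2(\R)$. By compactness, one finite-dimensional space of small $w$ gives a submersion for all $y$ and $E\in[-B,\Lambda]$. The condition ${\cal M}=\pm1$ has codimension $3$, while $(E,y)$ has dimension $2$. Hence almost every small $w$ in this space avoids it for all these $(E,y)$.

Now no two bands touch in $[-B,\Lambda]$. Suppose $E\leq\Lambda$ lies in $\spec h_y$ for all $y$. Then the index of its band is independent of $y$, by continuity. We have excluded this.
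\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Lemma \ref{L:gaps} and compactness, $\max_y\operatorname{dist}(E,\spec h_y)\geq c$ for $E\in[-B,\Lambda]$. Replace $\alpha$ by $\alpha+\epsilon\xi$, where $\epsilon>0$ is small. Let $h^D$ be the resulting operator on $[-20/\epsilon,20/\epsilon]$ with Dirichlet conditions. Let $U$ be the $\epsilon^{d+1}$-neighbourhood of its eigenvalues below $\Lambda+1$. There are $O(1/\epsilon)$ such eigenvalues, so $|U+\dots+U|=O(\epsilon)$.

Fix $E\in[-B,\Lambda]\setminus U$ and a maximizing $y\in[-\pi,\pi]$. On two intervals $J_\pm$ of length $c'/\epsilon$, centred at $(y\pm4\pi)/\epsilon$, the potential of $h$ is within $c/2$ of that of $h_y$. Hence $\|\phi\|_{H^1}\leq C\|(h-E)\phi\|$ for $\phi$ supported in $J_\pm$.

Put $p=2d+3$, and let $\|g\|=1$, $\|(h-E)g\|\leq\epsilon^p$. Apply the preceding inequality with $p$ nested cutoffs of $g$, whose first and second derivatives are $O(\epsilon)$. Each application gains a factor $\epsilon$. So the $H^1$ norm of $g$ on the middle halves of $J_\pm$ is $O(\epsilon^p)$. Let $\chi$ be a cutoff which equals $1$ between these middle halves and falls to $0$ inside them. Then $\|(h^D-E)\chi g\|\leq C\epsilon^p$. Since $E\notin U$, we get $\|\chi g\|\leq C\epsilon^{p-d-1}$.

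Divide $[-B,\Lambda]\setminus U$ into $O(\epsilon^{-p})$ sets $\Delta$ of diameter at most $\epsilon^p$. Take $E\in\Delta$ and $g=1_\Delta(h)f_i/\mu_i(\Delta)^{1/2}$, when $\mu_i(\Delta)>0$. Then
\[
\mu_i(\Delta)^{1/2}=\langle\chi g,f_i\rangle\leq C\epsilon^{p-d-1}.
\]
Summation gives $\mu_i([-B,\Lambda]\setminus U)\leq C\epsilon$. So $(u,\alpha+\epsilon\xi)\in{\cal O}_m$ for small $\epsilon$.
\end{proof}

\section{Appendices}

\subsection{Appendix 1. Proof of Lemma \ref{L:D}}

Adding coordinate vectors, we may assume that $r=d$. Let $X$ be the matrix of coordinates of $\omega_{d+1},\dots,\omega_b$ in the fixed basis. Then $\det(m_i\omega)$ is a fixed nonzero multiple of a polynomial $P(X)$ with integer coefficients and degree at most $d$. By the Cauchy--Binet formula, $P$ is a combination of the minors of $X$ of all sizes, including the constant $1$. Its coefficients are the maximal minors of $(m_1,\dots,m_d)$, up to sign. So $P\neq0$.

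The Remez inequality gives $|\{\omega\in\Omega:|P|\leq\epsilon\}|\leq C\epsilon^{1/d}$. There are at most $CL^{bd}$ tuples in $B_L$. Take $\epsilon=\gamma'L^{-d(bd+2)}$ and sum over integers $L\geq1$. The excluded measure tends to zero with $\gamma'$. Finally, the smallest singular value of $(m_i\omega)$ is at least $|\det(m_i\omega)|/(CL)^{d-1}$. \qed

\subsection{Appendix 2. Proof of Lemma \ref{L:VC}}

The lemma is a variant of \cite[Lemma 1.18]{B2}. We prove it by the symmetrization argument of \cite{VC}. We may assume that $\eta\leq1/4$. Choose $m+p+1$ independent uniform points in $[-D,D]^d$, where $m=\lfloor1/2\eta\rfloor$. Let $\pi_0$ be the probability that the first $p+1$ points lie in a common slice. Given such points and such a slice, the other $m$ points all miss it with probability at least $\frac12$. So, with probability at least $\pi_0/2$, some slice contains exactly the first $p+1$ points.

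By (S3), the slices cut out at most $(CmD^2)^p$ subsets of the sample. By symmetry,
\[
\frac{\pi_0}2\binom{m+p+1}{p+1}\leq(CmD^2)^p.
\]
Hence $\pi_0\leq D^C\eta$. \qed

\subsection{Appendix 3. Proof of Lemma \ref{L:elim}}

We use the following result of Bourgain \cite[Lemma 9.9]{B1}; see also \cite{JLS}. Let ${\cal S}\subset[0,1]^d\times[0,1]^d$ be semi-algebraic of degree $B$ and measure less than $\eta$, with $\log B\ll\log(1/\eta)$. Let $\epsilon>\eta^{1/2d}$. Then ${\cal S}={\cal S}_1\cup{\cal S}_2$, where:
\begin{itemize}
\item the projection of ${\cal S}_1$ to the first factor has measure less than $B^C\epsilon$;
\item ${\cal S}_2\cap{\cal L}$ has $d$-dimensional measure less than $B^C\epsilon^{-1}\eta^{1/2d}$ for every $d$-plane ${\cal L}$ onto which the coordinate vectors of the first factor have projections shorter than $\epsilon/100$.
\end{itemize}

Put $\eta_1=\eta^{1/(d+p)}$ and $\eta_2=\eta_1^{1/(2d+2p)}$. If $|S(\omega)|\leq\eta$, then $S(\omega)$ contains no ball of radius $C\eta_1$. Let $S'$ be the set of $(\omega,v)$ such that $S(\omega)$ contains no ball of radius $C\eta_1$, while $S(\omega,v)$ contains a ball of radius $\eta_2$. For $p=0$, the second condition is replaced by $v\in S(\omega)$. The set $S'$ has degree at most $D^C$, and $|v|\leq CD$ on it. By (S2) and Fubini's theorem,
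\[
|S'(\omega)|\leq D^C\eta_1\eta_2^{-p}\leq\eta_1^{1/3}\quad\text{for every }\omega.
\]
If $|S(\omega)|\leq\eta$ and $n\omega\notin S'(\omega)$, then (S2) gives the desired conclusion.

It remains to estimate the set of $\omega$ with $n\omega\in S'(\omega)$ for some $L'\leq|n|\leq L$. For such $n$ we have $|n\omega|\leq CD$. Since $\omega_1,\dots,\omega_d$ is a basis, this forces $|n_j|\geq cL'$ for some $j>d$. In particular, there is nothing to prove if $b=d$.

Fix $j$ and all frequency vectors other than $\omega_j$. Rescale the variables $(\omega_j,v)$ to unit cubes. The plane $v=n\omega$ then has slope at least $cL'/D$. Apply Bourgain's lemma with $\epsilon=CD/L'$; the same decomposition serves for all $n$. The exceptional $\omega_j$ have measure at most
\[
D^C/L'+D^CL^{b+1}\eta_1^{1/6d}.
\]
Integrate over the other vectors and sum over $j$. For large $C_1$ the result is at most $(L')^{-1/2}$. \qed

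\end{document}
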